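\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\bT}{\mathbb T}
\newcommand{\co}{\mathcal O}\newcommand{\cQ}{\mathcal Q}\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cG}{\mathcal G}
\newcommand{\fm}{\mathfrak m}\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}
\newcommand{\fh}{\mathfrak h}\newcommand{\fF}{\mathfrak F}
\newcommand{\loc}{\mathrm{loc}}\newcommand{\br}{\overline\rho}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
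\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\pr}{pr}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sel}{Sel}

\title{$p$-adic automorphy lifting without conditions at $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove a lifting theorem for conjugate self-dual $p$-adic Galois representations $\rho$ of CM fields, in any dimension, with no hypothesis at the places above $p$. In particular $\rho$ need not be de Rham. The conclusion is that, after a solvable base change, $\rho$ has a non-zero Hecke eigenspace in the completed cohomology of a definite unitary group. The reduction of $\rho$ may have small image, or be reducible with conjugate self-dual constituents: adequacy can be replaced by the existence of one element with distinct eigenvalues. The proof gives a big $R=\bT$ theorem up to nilpotents.
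\end{abstract}
\tableofcontents

\section{Introduction}

Fix an odd prime $p$, an integer $n\ge2$, an isomorphism $\overline\Q_p\cong\mathbb C$, and an imaginary CM field $F$ with maximal totally real subfield $F^+$ and complex conjugation $c$. For a definite unitary group $G$ in $n$ variables attached to $F/F^+$, a tame level $U^p$ and a finite extension $E/\Q_p$, let $\widehat S(U^p,E)$ be the space of continuous functions $G(F^+)\backslash G(\mathbb A_{F^+}^\infty)/U^p\to E$. We call a representation $\rho$ of $\Gal_F$ \emph{$p$-adically automorphic} if one of these spaces contains a non-zero eigenvector whose Hecke polynomials at almost all split places are the Frobenius polynomials of $\rho$. Being a point of the completed Hecke algebra is a priori weaker, since the dual of $\widehat S(U^p,E)$ is not finitely generated over that algebra.

\begin{theorem}\label{main}
Let $\rho:\Gal_F\to\GL_n(\overline\Q_p)$ be continuous, with semisimplified reduction $\br$. Assume the following.
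\begin{enumerate}
\item $\rho^c\cong\rho^\vee\varepsilon^{1-n}$, where $\varepsilon$ is the cyclotomic character.
\item $\rho$ ramifies at only finitely many places.
\item $\zeta_p\notin\overline F^{\ker\ad\br}$, and one of the following holds:
\begin{enumerate}
\item $\br$ is irreducible and $\br(\Gal_{F(\zeta_p)})$ is adequate in the sense of \cite{Th12};
\item some element of $\br(\Gal_{F(\zeta_p)})$ has $n$ distinct eigenvalues, and each irreducible constituent $\br_i$ of $\br$ satisfies $\br_i^c\cong\br_i^\vee\varepsilon^{1-n}$.
\end{enumerate}
\item $\br\cong\br_\Pi$ for a regular algebraic, conjugate self-dual, cuspidal automorphic representation $\Pi$ of $\GL_n(\mathbb A_F)$.
\end{enumerate}
Then $\rho|_{\Gal_L}$ is $p$-adically automorphic for some finite solvable CM extension $L/F$.
\end{theorem}

Theorem \ref{RT} gives explicit conditions under which no base change is needed. Under those conditions it also shows that the deformation space, unrestricted at $p$, has the expected dimension, and that its automorphic points are Zariski dense.

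Our starting point is Ding's theorem \cite[Thm.~1.1, Thm.~5.7]{Ding}. Besides 1, 2, 3(a) and 4, it requires that $p$ split completely in $F$, that $\rho$ be block triangular at $p$ with blocks of size at most $2$, that these blocks be residually generic, that the given automorphic lift be $\mathfrak B$-ordinary, and that $\rho$ be de Rham of regular weight and either non-critical or generic crystalline. Its proof has two parts. The lifting part shows that $\rho$ is $p$-adically automorphic after a solvable base change, and the second part proves classicality. Theorem \ref{main} reaches $p$-adic automorphy with none of the conditions at $p$, and in case 3(b) without residual irreducibility or adequacy.

Since $\rho$ need not be de Rham, classical automorphy cannot be the conclusion. We prove no classicality criterion, so the second part of Ding's argument is not extended here. We also do not prove that $p$-adic automorphy descends from $L$ to $F$.

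For $\GL_2/\Q$, results of this kind are due to Emerton \cite{Em} and, in the residually reducible case, to Pan \cite{Pan}; see \cite{OAI} for occurrence in the Hecke algebra when $p=2$. In higher rank, the lifting theorems of \cite{BLGGT,BLL} concern potentially diagonalizable representations with adequate reduction. The residually reducible theorems of Thorne and Allen--Newton--Thorne \cite{Th15,ANT} need $\rho$ to be ordinary and to have a Steinberg place. The infinite fern gives Zariski density of automorphic points under residual and local hypotheses \cite{Che,HMS}, but density does not produce eigenvectors. Gee and Newton \cite{GN} showed that, for large residual image and smooth local deformation rings, a bound on the Gelfand--Kirillov dimension of the mod $p$ eigenspace would imply both. Such a bound was proved for $\GL_2$ in generic unramified cases in \cite{BHHMS}.

Here is an outline of the proof. In \cite{Ding}, the $p$-adic Langlands correspondence for $\GL_2(\Q_p)$ turns ordinary parts into finite modules over the Hecke algebra. Our substitute is Proposition \ref{fibres}: if a patched Hecke algebra has at most the expected dimension, then the patched module has a faithful finite quotient. This needs the Gelfand--Kirillov bound, so we include a proof of it. That proof uses the infinitesimal characters of Dospinescu--Pa\v sk\=unas--Schraen \cite{DPS}, and follows Sorgdrager's method \cite{Sor} of taking symbols of central elements at several radii, which he applied to Banach representations of $\GL_2$.

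The main argument is in \S\ref{sec:patch}. As in Skinner--Wiles \cite{SW} and \cite{Th15,Pan}, connectedness forces automorphic and non-automorphic components to meet in a large set, and one wants to patch at a one-dimensional prime of that set. We have no weight space or Steinberg place with which to make the image large at such a prime. We use the Taylor--Wiles places for this purpose. We patch first, and apply connectedness to the patched ring. When there are many auxiliary places, inertia at one of them has distinct eigenvalues on the intersection. The matrix algebra $\cE$ spanned by a fixed normal subgroup then contains a maximal torus. If $\cE$ is proper, further auxiliary places make the locus where it stays the same too small to contain the intersection. So $\cE$ grows until it is the full matrix algebra, and then the Taylor--Wiles argument and Taylor's Ihara avoidance \cite{Tay} apply.

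\subsection{Notation}
The coefficient field $E$ is enlarged whenever convenient. It has ring of integers $\co$, uniformizer $\varpi$ and residue field $k$. We normalize $\val(p)=1$, and $\lg$ is the real logarithm to base $p$. We put
\[d=[F^+:\Q],\qquad d^\pm=d\,n(n\pm1)/2,\qquad\text{so that } d^++d^-=n^2d.\]
The \emph{grade} of a module $M$ over a ring $\Lambda$ is the least $i$ with $\Ext^i_\Lambda(M,\Lambda)\neq0$. Our Iwasawa algebras are Auslander regular, so lower bounds on the grade of finitely generated modules pass to subquotients and extensions (see \cite[App.~A]{GN}).

\section{Sen weights of Galois deformations}

We bound the Sen weights of a representation that is only slightly congruent to the trivial one. Let $K/\Q_p$ be finite, and suppose first that $K_\infty=K(\mu_{p^\infty})$ is a totally ramified $\Z_p$-extension. Let $\gamma$ generate its Galois group, let $K_j$ be its layers, and let $\pr_j:\widehat K_\infty\to K_j$ be the normalized traces.

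\begin{lemma}\label{traces}
There is $C_0>0$ such that, for all $j$, the operator $\gamma-1$ is invertible on $\ker\pr_j$, and both this inverse and $\pr_j$ lower valuations by at most $C_0p^{-j}$.
\end{lemma}
\begin{proof}
By \cite[\S3.1]{Tat}, the normalized trace $K_{m+1}\to K_m$ lowers valuations by $O(p^{-m})$. Summing gives the claim for $\pr_j$.

Let $v_m$ be the integer valuation of $K_m$, and let $0\ne x\in K_m\cap\ker\pr_{m-1}$. Write $x=x'+y$ with $y\in K_{m-1}$ and $p\nmid v_m(x')$. Then $y=-\pr_{m-1}x'$, so $v_m(y)$ and $v_m(x)$ are at least $v_m(x')-C'$ for a constant $C'$. The lower ramification number $i_l$ of $\gamma^{p^l}$ on $K_m$ is independent of $m>l$ and tends to infinity with $l$. Fix $l$ with $(p-1)i_l>C'$. For $m\ge l+2$ we have
\[v_m((\gamma^{p^l}-1)y)\ge v_m(y)+pi_l>v_m(x')+i_l=v_m((\gamma^{p^l}-1)x').\]
Hence $v_m((\gamma-1)x)\le v_m((\gamma^{p^l}-1)x)\le v_m(x)+C'+i_l$. So on the finite-dimensional space $K_m\cap\ker\pr_{m-1}$ the inverse of $\gamma-1$ lowers $\val$ by $O(p^{-m})$; the finitely many small $m$ only affect the constant. Now expand $x\in\ker\pr_j$ as $\sum_{m>j}(\pr_m-\pr_{m-1})x$.
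\end{proof}

\begin{proposition}\label{sen}
For every finite $K/\Q_p$ there is a constant $C$ with the following property. Let $0<s\le1$, let $E'/\Q_p$ be finite, and let $\rho:\Gal_K\to\GL_n(\co_{E'})$ be continuous with $\val(\rho(g)-1)\ge s$ for all $g$. Then all Sen weights of $\rho$ have valuation at least $\lg s-C$.
\end{proposition}
\begin{proof}
Enlarge $K$ so that Lemma \ref{traces} applies. Its estimates persist after tensoring with $E'$, for the tensor product norm. Every finite extension of $K_\infty$ has elements of trace $1$ with valuation arbitrarily close to $0$. So the first step of the Tate--Sen method (\cite[Cor.~3.2.2]{BC}, with $c_1=s/2$) gives a $\Gal_{K_\infty}$-invariant basis of $\mathbb C_p\otimes_{\Q_p}\rho$ in which the matrix $U$ of $\gamma$ has $\val(U-1)\ge s/2$.

Take the least $j\ge0$ with $\eta:=C_0p^{-j}\le s/20$. Write $U=1+U_1+U_2$ with $U_1=\pr_j(U-1)$, so that $\val U_i\ge s/2-\eta$. Solve $(1-\gamma)V=U_2$ in $\ker\pr_j$. Then $(1+V)^{-1}U\gamma(1+V)$ differs from $1+U_1$ by a matrix of valuation at least $\val U_2+s/2-3\eta$. Thus this change of basis raises $\val U_2$ by at least $s/4$. Iterating, we reach $U\in\GL_n(K_j\otimes E')$ with $\val(U-1)\ge s/4$.

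Let $T$ be the $E'$-linear operator $U\gamma$ on $(K_j\otimes E')^n$. As $\gamma$ is wildly ramified, $T-1$ raises valuations by at least $s'=\min(s/4,1/(e_Kp^j))$, and $s'/s$ is bounded below in terms of $K$. The Sen weights are the eigenvalues of $\log T/\log\varepsilon(\gamma)$. Those of $\log T$ have valuation at least $\min_{i\ge0}(p^is'-i)\ge\lg s'$.
\end{proof}

\section{$p$-adic automorphic representations}

\subsection{Global setup}
Let $\cG_n=(\GL_n\times\GL_1)\rtimes\{1,\jmath\}$ be the group of \cite[\S2.1]{CHT}. Our homomorphisms $r:\Gal_{F^+}\to\cG_n$ send exactly $\Gal_F$ to the identity component and have multiplier $\varepsilon^{1-n}\delta_{F/F^+}^n$. We write $\rho$ for the resulting $n$-dimensional representation of $\Gal_F$. A complex conjugation acts on $\ad r=M_n$ as minus the adjunction for a non-degenerate symmetric form. Until the end of \S\ref{sec:lift} we assume the following.

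\begin{hypothesis}\label{hyp}
\begin{enumerate}
\item $F/F^+$ is unramified, and $G$ is quasi-split, at all finite places.
\item $S=S_p\sqcup\Omega$ is a finite set of finite places of $F^+$ split in $F$, where $S_p$ consists of all places above $p$.
\item $\overline r:\Gal_{F^+}\to\cG_n(k)$ is unramified outside $S$, and $\zeta_p\notin\overline F^{\ker\ad\br}$. Moreover $\br$ is a sum of pairwise non-isomorphic absolutely irreducible $\br_i$ with $\br_i^c\cong\br_i^\vee\varepsilon^{1-n}$.
\item For $v\in\Omega$, $\br$ is trivial at $v$ and $\mathbf Nv\equiv1\pmod{p^n}$.
\item The module $M$ defined below is non-zero.
\end{enumerate}
\end{hypothesis}

For each split place $v$ we fix a place of $F$ above it, and so identify $G(F_v^+)$ with $\GL_n(F_v^+)$. If $v\nmid p$, let $\Delta_v$ be the maximal $p$-quotient of $(k_v^\times)^n$, and let $U_1(v)$ be the kernel of the map from the Iwahori subgroup to $\Delta_v$. Take $U^p$ equal to $U_1(v)$ at $v\in\Omega$ and hyperspecial outside $S$. Put
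\[M=\Hom_\co\big(\widehat S(U^p,\co)_{\br},\co\big),\qquad \mu=\prod_{v\in S_p}\mu_{p^\infty}(F_v^+),\qquad\Delta=\mu\times\prod_{v\in\Omega}\Delta_v.\]
The subscript $\br$ denotes localization at the corresponding maximal ideal of the Hecke algebra, and $\mu$ acts through the centre of $G(F^+\otimes\Q_p)$.

Let $H\subset G(F^+\otimes\Q_p)$ be a small principal congruence subgroup. A torsion element of $G(F^+)$ conjugate into $\mu\times H$ is a $p$-power root of unity in $F$, hence trivial. So the relevant arithmetic stabilizers are trivial, and $M$ is finite free over the local ring $\co[[\Delta\times H]]$. For a character $\theta:\Delta\to\co^\times$, put $M_\theta=M\otimes_{\co[\Delta],\theta}\co$. It is non-zero, and $M_\theta/\varpi$ does not depend on $\theta$.

Let $\theta_0$ be any character trivial on the groups $\Delta_v$. Let $\theta_1$ be a character whose $n$ components on $\Delta_v$ are distinct for each $v\in\Omega$. From now on $\theta$ stands for either of them.

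\subsection{Galois deformations}
The homomorphism $\overline r$ is Schur in the sense of \cite[Def.~2.1.6]{CHT}. So $H^0(\Gal_{F^+},\ad\overline r)=0$, and its deformations unramified outside $S$ have a universal ring $R$. The centralizer $Z$ of $\overline r$ is a product of copies of $\{\pm1\}$, one for each $\br_i$, and acts on $R$. By \cite[Prop.~3.2]{ANT}, $R^Z$ is the closed subalgebra generated by the coefficients of the characteristic polynomials of elements of $\Gal_F$. Since $p$ is odd, taking $Z$-invariants is exact. The map $\Spec R\to\Spec R^Z$ is finite, and its fibres are the $Z$-orbits.

\begin{lemma}\label{points}
Let $\rho':\Gal_F\to\GL_n(\overline\Q_p)$ be continuous, semisimple and unramified outside $S$, with $\rho'^c\cong\rho'^\vee\varepsilon^{1-n}$ and semisimplified reduction $\br$. Then $\rho'$ comes from a point of $R$.
\end{lemma}
\begin{proof}
The irreducible summands of $\rho'$ have disjoint sets of residual constituents, so each is conjugate self-dual. Each thus has a symmetric or alternating pairing, which is perfect on a stable lattice after extending scalars \cite[Lem.~2.1.4, 2.1.5]{CHT}. In the reduction, an isotropic irreducible subrepresentation would occur twice. So the reduction is an orthogonal sum of some of the $\br_i$. The pairing on $\br_i$ is unique up to a scalar. Hence all the signs agree with that of $\overline r$, and the sum of the reductions is conjugate to $\overline r$ over $\overline k$.
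\end{proof}

Let $R_v^\square$ be the unrestricted framed deformation ring at $v$, and $R^\loc=\widehat\otimes_{v\in S}R_v^\square$. The character $\theta$ defines a quotient $R^\loc_\theta=R_{p,\theta}\widehat\otimes R_{\Omega,\theta}$. At $v\in S_p$ we fix the determinant on $\mu_{p^\infty}(F_v^+)$, and at $v\in\Omega$ we fix the characteristic polynomials of inertia. In both cases the values are those which local-global compatibility prescribes for classical forms contributing to $M_\theta$. The quotient $R^\loc_\theta/\varpi$ of $R^\loc$ does not depend on $\theta$. We use two results on these rings.
\begin{itemize}
\item[(L1)] Each factor of $R_{p,\theta}$ is $\co$-flat, and its reduction modulo $\varpi$ is a normal domain of dimension $n^2+n^2[F_v^+:\Q_p]$ \cite[Thm.~1.1, 1.2]{BIP}.
\item[(L2)] The components of $\Spec R_{\Omega,\theta}$ have dimension $1+n^2|\Omega|$, have generic characteristic $0$, and are geometrically irreducible. For $\theta_1$ there is only one. For $\theta_0$, each generic point of the special fibre lies on only one of them. See \cite[Prop.~3.1]{Tay}, \cite[\S3]{Th12} and \cite[Lem.~3.3]{BLGHT}.
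\end{itemize}
We also use the localization theorem for normality \cite{Nis}: a flat local map of noetherian rings, with complete source and geometrically normal closed fibre, has geometrically normal fibres. As $k$ is perfect, it shows that $R_{p,\theta}/\varpi$ is normal.

\begin{lemma}\label{comp}
Let $R_{\Omega,\theta}\to B$ be a flat local map of noetherian local rings with normal closed fibre. Then the irreducible components of $\Spec B$ are the preimages of those of $\Spec R_{\Omega,\theta}$.
\end{lemma}
\begin{proof}
Let $\Spec\widetilde C$ be the normalization of a component. The ring $\widetilde C$ is complete local, with residue field $k$ by geometric irreducibility. So $\widetilde C\otimes_{R_{\Omega,\theta}}B$ is local. It is normal by the localization theorem, hence a domain. Thus each preimage is irreducible, and by faithful flatness none contains another.
\end{proof}
In particular $R^\loc_\theta$ is equidimensional of dimension $1+n^2|S|+n^2d$.

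\subsection{Hecke operators}\label{sec:hecke}
Let $V$ be an irreducible algebraic representation of $G(F^+\otimes\Q_p)$. The space $\Hom_H^{\rm cts}(M,V)$ is a finite-dimensional space of classical automorphic forms, on which the Hecke operators act semisimply. Each eigensystem has a Galois representation as in Lemma \ref{points}. Its Hodge--Tate weights at an embedding $\sigma$ are the $\lambda_{\sigma,i}-i+1$, where $\lambda$ is the highest weight of $V^\vee$ (\cite[Thm.~6.5]{Th12}, with the conventions of \cite{Ding}).

Let $D(H)$ be the algebra of locally analytic distributions on $H$. By Amice's theorem, polynomials in the matrix entries are dense in the locally analytic functions on $H$. As $M$ is free over $\co[[H]]$, the maps $M\to V$ therefore separate the points of $D(H)\otimes_{\co[[H]]}M$. The same holds for $M_\theta$. In particular the Hecke action extends to an action of $R^Z$ on $M$. On $M_\theta$ it factors through $R_\theta^Z$, where $R_\theta$ is the quotient of $R$ given by the local conditions $R_\theta^\loc$. We write $\bT$ and $\bT_\theta$ for the images of these actions, and $\fm$ for the maximal ideal of $\bT$.

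\section{Fibres of completed cohomology}

\subsection{Nilpotent pencils}
Call $(A,B)\in M_n(\overline k)^2$ a \emph{nilpotent pair} if all linear combinations of $A$ and $B$ are nilpotent. For a power $q$ of $p$, let $A^{(q)}$ be the entrywise $q$-th power of $A$. Nilpotent pairs are studied in characteristic zero in \cite{CM}. The first half of the next proof adapts the argument for the isotropy of the global nilpotent cone (Laumon; see \cite{Gin}).

\begin{lemma}\label{pencil}
Let $\mathcal Z$ be the variety of $(A_1,\dots,A_h)$ such that $(A_i,A_{i+1})$ is a nilpotent pair for $1\le i\le h$, where $A_{h+1}=A_1^{(q)}$. Then $\dim\mathcal Z\le h\,n(n-1)/2$.
\end{lemma}
\begin{proof}
Let $K/\overline k$ be a field, $A\in M_n(K)$ a nilpotent matrix and $\partial$ a $\overline k$-derivation of $K$. Choose $g\in\GL_n(K)$ with $g^{-1}Ag$ strictly upper triangular, and put $\lambda_A(\partial)=\tr(A\,\partial g\,g^{-1})$. This is unchanged if $g$ is multiplied on the right by an upper triangular or a constant matrix. By the Bruhat decomposition it does not depend on $g$. If we take $g^{-1}Ag$ in Jordan form and put $a=\partial g\,g^{-1}$, $a'=\partial'g\,g^{-1}$, then
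\[\partial A=[a,A],\qquad d\lambda_A(\partial,\partial')=-\tr(A[a,a']).\]
So $d\lambda_A$ is the pullback of a symplectic form $\omega_A$ on $[M_n(K),A]$.

Suppose that $A+xB$ is nilpotent over $K(x)$, and extend $\partial$ by $\partial x=0$. For each point of $\mathbb P^1_{\overline K}$, the matrix $g$ for $A+xB$ can be chosen invertible over the local ring of the corresponding place of $K(x)$, by the Iwasawa decomposition. These local rings are $\partial$-stable. So $\lambda_{A+xB}(\partial)$ is a polynomial in $x$ of degree at most $1$. Specializing at $0$, $1$ and $\infty$ gives $\lambda_{A+B}=\lambda_A+\lambda_B$.

Apply this at a generic point of the variety of nilpotent pairs in $O_1\times O_2$, where $O_i$ is a nilpotent orbit of dimension $o_i$. The map $\partial\mapsto(\partial A,\partial B,\partial(A+B))$ is injective, and its image is isotropic for $\omega_A+\omega_B-\omega_{A+B}$. So that variety has dimension at most $(o_1+o_2+n(n-1))/2$. Its fibres over $O_2$ are conjugate, so they have dimension at most $(o_1-o_2+n(n-1))/2$.

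Now fix the orbit $O_i$ of each $A_i$, so that $O_{h+1}=O_1$, and let $\mathcal Z'\subset\mathcal Z$ be the resulting stratum. The variety of all chains of nilpotent pairs $(B_i)\in\prod_{i\le h+1}O_i$ has dimension at most $o_1+h\,n(n-1)/2$. Conjugation maps $\GL_n\times\mathcal Z'$ to it. On a fibre, $g^{(q)}g^{-1}$ conjugates $B_{h+1}$ to $B_1^{(q)}$, and $g\mapsto g^{(q)}g^{-1}$ has finite fibres. So the fibres have dimension at most $n^2-o_1$, which gives the bound.
\end{proof}

\subsection{The closed fibre}
\begin{proposition}\label{GK}
For a suitable $H$, the $k[[H]]$-module $M/\fm M$ has grade at least $d^+$.
\end{proposition}
\begin{proof}
Step (1): valuations. Let $v\in S_p$ have ramification index $e$, residue degree $f$ and uniformizer $\pi$. Choose integers $w_m\ge2$, for $m>-e$, such that $w_{m+e}=pw_m$ and the differences $w_{m+1}-w_m$ are positive and strictly increasing. To do so, round a large multiple of $p^{m/e}$ for $-e<m\le0$. Let $(\eta_l)$ be a $\Z_p$-basis of $W(k_v)$, and let $(u_{il})$ be the basis of $F_v^+$ trace-dual to $(\pi^i\eta_l)_{0\le i<e,\,l}$.

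For a large integer $a$, let $\fh$ be the $\Z_p$-span of the matrices $p^au_{il}E_{\alpha\beta}$, for all $v\in S_p$, and let $H=\exp\fh=1+\fh$. Give $p^au_{il}E_{\alpha\beta}$ the weight $w_{-i}$. List these basis vectors as $\xi_j$, with weights $w(\xi_j)$. Since $[\fh,\fh]$ is divisible in $\fh$ by a large power of $p$, the Campbell--Hausdorff formula shows that
\[\exp\Big(\sum a_j\xi_j\Big)\longmapsto\min_j\big(w(\xi_j)+\val a_j\big)\]
is a $p$-valuation on $H$, with ordered basis $(\exp\xi_j)$ and abelian graded Lie algebra.

Choose a surjection $A=\co[[x_1,\dots,x_{h}]]\to\bT$ and put $\Lambda=A[[H]]$. Its elements are power series $\sum c_\nu\mathbf b^\nu$ in the ordered variables $x_i$, of weight $1$, and $b_j=[\exp\xi_j]-1$, of weight $w(\xi_j)$. Let $|\nu|$ be the weight of $\mathbf b^\nu$. For rational $0<s\le1$ put
\[v_s\Big(\sum c_\nu\mathbf b^\nu\Big)=\min_\nu(\val c_\nu+s|\nu|).\]
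By Lazard's theorem \cite[\S28]{Sch}, $v_1(\mathbf b^\nu\mathbf b^{\nu'}-\mathbf b^{\nu+\nu'})>|\nu+\nu'|$. Since $v_s\ge sv_1$ on $\Lambda$, each $v_s$ is a valuation. The completion $\Lambda_s$ of $\Lambda[1/p]$ has the commutative graded ring $k[\varpi^{\pm1}][x,X]$, where $X_j$ is the symbol of $b_j$. Likewise $\Lambda/\varpi$, filtered by the weighted order $\ord$, has graded ring $k[x,X]$. The algebra $D(H)$ consists of the series in the $b_j$ that converge for all $s$, and $\xi_j=\log(1+b_j)$ \cite[\S4]{ST}.

\medskip
Step (2): symbols. Write $M=\Lambda^{h'}/J$. Let $\overline J$ be the reduction of $J$, and $J_s$ the closure of $J[1/p]$ in $\Lambda_s^{h'}$. We claim that for small $s$
\begin{equation}\label{symb}
\gr J_s\subset(\gr\overline J)[\varpi^{\pm1}]
\end{equation}
(compare \cite{ST,Sor}). Choose finitely many $f_i\in J$ such that the symbols of the $\overline f_i$ generate $\gr\overline J$. For small $s$, the $v_s$-symbol of $f_i$ is the symbol of $\overline f_i$. Given $f\in J$, write $\overline f=\sum\overline a_i\overline f_i$ with $\ord\overline a_i+\ord\overline f_i\ge\ord\overline f$. Lift $\overline a_i$ to $a_i$ using Teichm\"uller coefficients. Then $v_s(a_if_i)\ge s\ord\overline f\ge v_s(f)$. As $M$ is $\varpi$-torsion free, $f-\sum a_if_i=\varpi f'$ with $f'\in J$. Repeat with $f'$. After finitely many steps the remainder has valuation greater than $v_s(f)$. This proves (\ref{symb}), since passing to the closure creates no new symbols.

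\medskip
Step (3): the centre. Fix $v\in S_p$ and $\sigma:F_v^+\to E$. In the enveloping algebra of the $\sigma$-factor $\mathfrak{gl}_n$ of $\fh\otimes E$, choose central elements $z_1,\dots,z_n$ such that the leading term of $z_i$ is the degree $i$ coefficient $P_i$ of the characteristic polynomial of the matrix $(E^\sigma_{\alpha\beta})$. By Harish-Chandra, $z_i$ acts on the representation $V$ of \S\ref{sec:hecke} by a fixed symmetric polynomial, of degree at most $i$, in the corresponding $\sigma$-Hodge--Tate weights.

The Sen polynomial varies analytically over $(\Spf R)^{\rm rig}$ (Sen; see \cite{DPS}), and its values are $Z$-invariant. So the same symmetric polynomial in the Sen weights defines a function $\chi_i$ on $\mathfrak X=(\Spf\bT)^{\rm rig}$. A power of $\fm$ acts on the free $\co[[H]]$-module $M$ by matrices with entries in the maximal ideal. Hence the action of $\bT$ on $D(H)\otimes M$ extends continuously to $\co(\mathfrak X)$. Every Hecke eigenvector in $\Hom_H^{\rm cts}(M,V)\otimes\overline E$ kills the image of $z_i-\chi_i$. So $z_i=\chi_i$ on $D(H)\otimes M$, by \S\ref{sec:hecke}. This is the argument of \cite{DPS}.

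Let $\mathfrak X_s\subset\mathfrak X$ be the affinoid on which all $\val x_j\ge s$. Its ring of functions acts on $\Lambda_s^{h'}/J_s$. The map $D(H)\otimes M\to\Lambda_s^{h'}/J_s$ is continuous and $\bT$-linear, hence $\co(\mathfrak X)$-linear. So all powers of $z_i$ and $\chi_i$ agree on the image of $M$.

A fixed power of the maximal ideal of $R$ lies in the ideal generated by that of $R^Z$. So Proposition \ref{sen}, applied over the splitting field of $\br$ at $v$, gives a constant $C_1$, independent of $a$, such that for small $s$
\begin{equation}\label{growth}
\val\chi_i\ge i\lg s-C_1\quad\text{at all points of }\mathfrak X_s.
\end{equation}

\medskip
Step (4): equations. Arrange the $b_j$ belonging to $v$ in matrices $b_{il}$, with symbols $X_{il}$. Taking logarithms entrywise, we have
\[\Phi:=(p^aE^\sigma_{\alpha\beta})=\sum_{i,l}\sigma(\pi^i\eta_l)\log(1+b_{il}).\]
For $m=ej-i$ with $0\le i<e$, put $Y_m=\sum_l\overline{\sigma(\eta_l)}\,X_{il}^{(p^j)}$. The terms of $\Phi$ with index $i$ and exponent $p^j$ have valuation $-m/e+sw_m$. Those whose exponent is a larger prime-to-$p$ multiple of $p^j$ have greater valuation.

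Take $s=s_m=1/(e(w_{m+1}-w_m))$. By strict convexity the least valuation $\beta_m$ is attained exactly at $m$ and $m+1$. Up to a unit, the symbol of $\Phi$ is then $Y_m+uY_{m+1}$, where $u$ is a non-zero constant times a negative power of $\varpi$. The difference $\beta_m-\lg s_m$ is periodic in $m$ and independent of $a$. By (\ref{growth}) we may therefore fix $a$ so large that $\val(p^{ai}\chi_i)\ge i\beta_m+1$ on $\mathfrak X_{s_m}$, for all $v$, all $i$ and all large $m$.

As $\beta_m\to-\infty$, the lower order terms of $z_i$ are negligible for large $m$. So $p^{ai}z_i$ has valuation at least $i\beta_m$, and its class in that degree is a unit times $P_i(Y_m+uY_{m+1})$. By the spectral radius formula on $\mathfrak X_s$, some power $(p^{ai}\chi_i)^N$ lifts to a series $\psi$ in the $x_j$ with $v_s(\psi)>Ni\beta_m$. The element $(p^{ai}z_i)^N-\psi$ multiplies each basis vector of $\Lambda_s^{h'}$ into $J_s$. By (\ref{symb}), $P_i(Y_m+uY_{m+1})^N$ kills $\gr(M/\varpi)[\varpi^{\pm1}]$. Since $u$ takes every value in $\overline k^\times$, the pair $(Y_m,Y_{m+1})$ is nilpotent at every point of the support of $\gr(M/\varpi)$.

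Use $ef$ consecutive large values of $m$. These $Y_m$ determine the $X_{il}$ on $\overline k$-points, because the matrix formed by the Frobenius conjugates of a basis of $k_v$ is invertible. Moreover $Y_{m+ef}=Y_m^{(p^f)}$. Applying Lemma \ref{pencil} at each $v$, we find that the support of the quotient $\gr(M/\fm M)$ in $\Spec k[X]$ has dimension at most $d^-$. Its codimension is the grade of $M/\fm M$ \cite[Ch.~III, \S2.5]{LvO}.
\end{proof}

\subsection{The other fibres}
We keep this $H$ from now on. The next statement combines the miracle flatness of \cite{GN} with an observation from the theory of solid modules \cite{Hoc}.

\begin{proposition}\label{fibres}
Let $\co_\infty=\co[[y_1,\dots,y_t]]$, and let $M_\infty\ne0$ be finite free over $\Lambda=\co_\infty[[H]]$. Let $T\subset\mathrm{End}_\Lambda(M_\infty)$ be a commutative complete noetherian local $\co_\infty$-subalgebra with residue field $k$. Suppose that $M_\infty/\fm_TM_\infty$ has grade at least $d^+$ over $k[[H]]$, and that $\dim T\le1+t+d^+$. Then $T$ is equidimensional of dimension $1+t+d^+$, and $M_\infty$ has a continuous quotient that is a faithful finite $T$-module.

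In particular, for every ideal $I\subset T$, the annihilator of $M_\infty/IM_\infty$ has the same radical as $I$. Also, every $\overline\Q_p$-point of $T$ has a non-zero eigenvector in the continuous dual of $M_\infty$.
\end{proposition}
\begin{proof}
Put $D=t+d^+$. As $T$ is $\co$-flat, there is a finite local map $A=\co[[x_1,\dots,x_D]]\to T$. Let $K_\bullet$ be the Koszul complex of $(\varpi,x_1,\dots,x_D)$ on $M_\infty$. Over $\Lambda$, the module $M_\infty/\fm_TM_\infty$ has grade at least $D+1$, hence so does each $M_\infty/\fm_A^jM_\infty$. By the Artin--Rees lemma for centrally generated ideals, $H_i(K_\bullet)$ is a subquotient of $K_i/\fm_A^jK_i$ for large $j$. So it too has grade at least $D+1$.

Suppose that $i>0$ is maximal with $H_i\ne0$. Then $H_i$ embeds in the cokernel of $K_{i+1}\to K_i$, which has a finite free resolution of length at most $D$. This is impossible, as $\Ext^j_\Lambda(H_i,\Lambda)=0$ for $j\le D$. Hence $\mathrm{Tor}_1^A(k,M_\infty)=0$. By the topological Nakayama lemma, $M_\infty$ is a product of copies of $A$.

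Each coordinate $\ell:M_\infty\to A$ gives a continuous $T$-linear map $M_\infty\to\Hom_A(T,A)$, sending $m$ to $a\mapsto\ell(am)$. The annihilators of the images are $A$-saturated ideals of $T$ with zero intersection. Since $T$ has finite rank, finitely many of them already have zero intersection. The image of $M_\infty$ in the corresponding finite sum is the required quotient $M'$. It is $A$-torsion free, hence so is $T$, which gives equidimensionality. The last assertions follow from Nakayama's lemma for $M'$.
\end{proof}

\section{Patching and automorphy lifting}\label{sec:patch}

Except in the adequate case of \S\ref{sec:lift}, we assume that $\br(\Gal_{F(\zeta_p)})$ contains an element with $n$ distinct eigenvalues.

\subsection{Auxiliary primes}\label{sec:aux}
An \emph{auxiliary place} is a split place $v\notin S$ with $\mathbf Nv\equiv1\pmod p$, at which $\br(\mathrm{Frob}_v)$ has distinct eigenvalues, together with an ordering of them. Every lift of $\br$ at $v$ is a sum of characters, so $R_v^\square$ is a power series ring in $n^2$ variables over $\co[\Delta_v]$.

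For a finite set $Q$ of such places, let $R_Q$ allow ramification in $S\cup Q$. Define $M_{Q,\theta}$ using level $U_1(v)$ at $v\in Q$, and taking the summand on which the Iwahori--Hecke operators have the chosen ordering of residual eigenvalues. This is a module over $R_{Q,\theta}^Z$. It is finite free over $\co[\Delta_Q][[H]]$, where $\Delta_Q=\prod_{v\in Q}\Delta_v$ acts through $R_Q^Z$, and its $\Delta_v$-coinvariants are $M_{Q\setminus\{v\},\theta}$.

These facts are standard (see \cite[\S\S5--6]{KT}), and need neither irreducibility of $\br$ nor $p>n$. Indeed, the local components at $v$ that occur are irreducible principal series. So the projection from hyperspecial level to our summand at Iwahori level is a map between modules of equal rank. It is injective modulo $\varpi$, because the Iwahori--Hecke algebra becomes $k[\Z^n\rtimes S_n]$, spherical vectors are $S_n$-invariant, and $S_n$ permutes the summands simply transitively.

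We patch with a non-principal ultrafilter $\fF$ on the positive integers, following \cite{Scho}; sequences of primes are used in a similar way in \cite{Swe}. Statements indexed by $N$ are understood to hold for $\fF$-almost all $N$. A \emph{datum} $\cQ$ is a finite set of sequences $v=(v_N)$ of auxiliary places, termwise distinct, with $\mathbf Nv_N\to1$ in $\Z_p$ along $\fF$. Write $Q_N$ for the set of $N$-th terms, and put $t=t(\cQ)=n|\cQ|$.

It is convenient to patch the Galois groups themselves. Let $\Gamma_N$ be the Galois group over $F^+$ of the maximal pro-$p$ extension of $\overline F^{\ker\overline r}(\zeta_p)$ unramified outside $S\cup Q_N$. Let $\Gamma_N(j)$ be the $j$-th iterated Frattini subgroup of this pro-$p$ part. The groups $\Gamma_N$ have boundedly many topological generators, so $\Gamma_N/\Gamma_N(j)$ has order bounded in terms of $j$. Put
\[\Gamma_\cQ=\varprojlim_j\prod\nolimits_\fF\Gamma_N/\Gamma_N(j).\]
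This profinite group is topologically finitely generated. A continuous homomorphism from it to a finite group is the same as a system of such homomorphisms from the $\Gamma_N$. In particular, for a finite $p$-primary module, $H^1$ of $\Gamma_\cQ$ equals $H^1$ of $\Gal_{F^+,S\cup Q_N}$.

The group $\Gamma_\cQ$ carries $\overline r$ and $\varepsilon$, complex conjugations $c_v$, maps from the decomposition groups at $S$, and a subgroup $\Gamma'_\cQ$ of index $2$ corresponding to $F$. For $v\in\cQ$, Frobenius lifts and generators of tame inertia give commuting elements $\phi_v,\tau_v\in\Gamma_\cQ'$. For $\cQ\subset\cQ'$, killing the new $\tau_v$ in $\Gamma_{\cQ'}$ gives $\Gamma_\cQ$. We put $\Gamma^1_\cQ=\ker\overline r\cap\ker\varepsilon$, a normal subgroup containing all the $\tau_v$.

\begin{lemma}\label{cheb}
Let $\sigma\in\Gamma'_\cQ$, with $\varepsilon(\sigma)=1$ and with $\br(\sigma)$ having distinct eigenvalues. Then there is a datum $\cQ\sqcup\{v\}$ such that $\phi_v$ maps to $\sigma$. Such elements $\sigma$ always exist.
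\end{lemma}
\begin{proof}
A diagonal argument represents $\sigma$ by elements $\sigma_N\in\Gamma_N$. By Chebotarev's theorem, choose $v_N\notin S\cup Q_N$ with Frobenius $\sigma_N$ in $\Gamma_N/\Gamma_N(N)$. For existence, take the prime-to-$p$ part of a lift of the given element of $\br(\Gal_{F(\zeta_p)})$.
\end{proof}

\subsection{Patching I: good primes}
Let $R_\cQ$ be the universal deformation ring of $\overline r$ on $\Gamma_\cQ$; it equals $\varprojlim_j\prod_\fF R_{Q_N}/\fm^j$. Its $S$-framed version $R_\cQ^\square$ is a power series ring over it in $n^2|S|$ variables, and is an $R^\loc$-algebra. Put $X_\cQ=\Spec R_\cQ$, and let $X_{\cQ,\theta}=\Spec R_{\cQ,\theta}$ be the closed subscheme given by $R_\theta^\loc$. We pull closed subsets of $X_\cQ$ back to $\Spec R_\cQ^\square$, and view points of $X_\cQ$ there through the zero section.

Write the eigenvalues of $\tau_v$ in the universal deformation as $1+y_{v,i}$. This makes $R_\cQ^Z$ an algebra over $\co_\cQ=\co[[y_{v,i}]]$, which has $t$ variables. Let
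\[M_{\cQ,\theta}=\varprojlim_J\prod\nolimits_\fF M_{Q_N,\theta}/J,\]
where $J$ runs over the open ideals of $\co_\cQ[[H]]$. It is finite free over $\co_\cQ[[H]]$, and $M_{\cQ,\theta}/\varpi$ does not depend on $\theta$. The rings $R_{Q_N}$ are $Z$-equivariant quotients of a single power series ring, so their invariants patch to $R_\cQ^Z$. Thus $R_{\cQ,\theta}^Z$ acts on $M_{\cQ,\theta}$. For $\cQ\subset\cQ'$, killing the new variables $y_{v,i}$ turns $R_{\cQ'}$ and $M_{\cQ',\theta}$ into $R_\cQ$ and $M_{\cQ,\theta}$. In particular $X_\cQ\subset X_{\cQ'}$.

Let $\bT_{\cQ,\theta}$ be the image of this action, and $\cA_{\cQ,\theta}\subset X_{\cQ,\theta}$ the preimage of $\Spec\bT_{\cQ,\theta}$. The closed fibre of $M_{\cQ,\theta}$ is a quotient of $M/\fm M$. Suppose that
\begin{equation}\label{dimT}
\dim\bT_{\cQ,\theta}\le1+t+d^+\qquad\text{for }\theta=\theta_0,\theta_1.
\end{equation}
Then Propositions \ref{GK} and \ref{fibres} show that:
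\begin{itemize}
\item[(A1)] $\cA_{\cQ,\theta}$ is equidimensional of dimension $1+t+d^+$;
\item[(A2)] the special fibre of $\cA_{\cQ,\theta}$ does not depend on $\theta$, as a set;
\item[(A3)] $\cA_{\cQ,\theta}\cap X_{\cQ_0}=\cA_{\cQ_0,\theta}$ for every $\cQ_0\subset\cQ$.
\end{itemize}

\begin{lemma}\label{pres}
There is a presentation $R_\cQ^\square\cong R^\loc[[x_1,\dots,x_m]]/(f_1,\dots,f_l)$ with $m-l=t-d^-$. In particular, all components of $X_{\cQ,\theta}$ have dimension at least $1+t+d^+$.
\end{lemma}
\begin{proof}
The hypothesis on $\zeta_p$ gives $H^0(\Gal_{F^+},\ad\overline r(1))=0$. By \cite[Cor.~2.2.12, Lem.~2.3.4]{CHT}, the deformation ring framed at $S\cup Q_N$ has a presentation over $R^\loc\widehat\otimes\big(\widehat\otimes_{v\in Q_N}R_v^\square\big)$ with $d^-$ more relations than variables. Both numbers are bounded as $N$ varies. Each $R_v^\square$ is a power series ring in $n^2+n$ variables modulo $n$ elements $(1+y_{v,i})^{p^a}-1$, and these elements tend to $0$ along $\fF$. Pass to the limit, and kill the $n^2|\cQ|$ extra framing variables.
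\end{proof}

Let $X_\cQ^\Omega$ be the closed subset where $\varpi=0$ and $\rho$ is trivial at all places of $\Omega$. It lies in each $X_{\cQ,\theta}$, where by (L2) it is cut out as a set by $1+n^2|\Omega|$ equations. We call $\fp\in X_\cQ^\Omega$ \emph{good} if the space of continuous $R^\loc$-derivations $R_\cQ^\square\to\kappa(\fp)$ has dimension at most $t-d^-$.

\begin{lemma}\label{good}
Let $\fp$ be good.
\begin{enumerate}
\item[(1)] The components of $X_{\cQ,\theta}$ through $\fp$ have dimension at most $1+t+d^+$.
\item[(2)] If (\ref{dimT}) holds and $\fp\in\cA_{\cQ,\theta}$, then they all lie in $\cA_{\cQ,\theta}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $R_\cQ^\square=R^\loc[[x_1,\dots,x_m]]/I$. As $\fp$ is good, there are $m-t+d^-$ elements $f_i\in I$ whose Jacobian matrix $(\partial f_i/\partial x_j)$ has a maximal minor invertible at $\fp$. Put $B_\theta=R_\theta^\loc[[x]]_\fp/(f_i)$.

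The map $R^\loc_\theta\to R^\loc_\theta[[x]]$ is regular, since its source is complete. The Jacobian condition makes the $f_i$ part of a regular system of parameters of the fibre, at every point of $\Spec B_\theta$. So $B_\theta$ is flat over $R_\theta^\loc$ with regular fibres. By (L1), it is flat over $R_{\Omega,\theta}$ with normal closed fibre, and Lemma \ref{comp} applies. The closures of its components have dimension $\dim R_\theta^\loc+t-d^-=1+t+d^++n^2|S|$. As $(R_{\cQ,\theta}^\square)_\fp$ is a quotient of $B_\theta$, this proves (1).

For (2), by (A2) we have $\fp\in\cA_{\cQ,\theta}$ for both characters. By (A1), $\cA_{\cQ,\theta}$ meets $\Spec B_\theta$ in a non-empty union of components. For $\theta_1$ there is only one component, so we get all of $\Spec B_{\theta_1}$. Since $B_{\theta_0}/\varpi=B_{\theta_1}/\varpi$, (A2) shows that $\cA_{\cQ,\theta_0}$ contains the special fibre of $\Spec B_{\theta_0}$. By (L2) and faithful flatness, each component of $\Spec B_{\theta_0}$ has a point of characteristic $p$ lying on no other component. So all the components lie in $\cA_{\cQ,\theta_0}$.
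\end{proof}

\subsection{Patching II: enlarging the image}
Let $\fp$ be a one-dimensional prime of $R_\cQ/\varpi$. Its residue field $\kappa$ is a local field of characteristic $p$. For a $\Gamma_\cQ$-stable subspace $V\subset\ad r_\fp$, define
\begin{align*}
\Sel_\cQ(V)&=\{x\in H^1(\Gamma_\cQ,V): x\text{ is trivial at each }v\in S\},\\
\Sel^*_\cQ(V)&=\{x\in H^1(\Gamma_\cQ,V^*(1)): x\text{ is trivial on }\overline{\langle\phi_v,\tau_v\rangle}\text{ for each }v\in\cQ\}.
\end{align*}
These spaces are finite-dimensional. For $v\in S$, let $h_v^i(V)$ be the dimension of the local $H^i$.

\begin{lemma}\label{GW}
If $\Sel^*_\cQ(V)=0$, then
\[\dim\Sel_\cQ(V)+\sum_{v\in S}h_v^0(V)\le t-\sum_{v\mid\infty}\dim V^{c_v}.\]
If moreover $V=\ad r_\fp$ and $\fp\in X_\cQ^\Omega$, then $\fp$ is good.
\end{lemma}
\begin{proof}
Let $V^\circ$ be a stable lattice and $u$ a uniformizer of $\kappa$. The finite module $V^\circ/u^m$ is a module over $\Gamma_N$. Apply to it the Greenberg--Wiles formula \cite[Thm.~2.19]{DDT}, with zero local conditions at $S$ and no condition at $Q_N$.

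Each group in the formula has length $m\delta+O(1)$, where $\delta$ is the dimension of the same group for $V$. Indeed, all the Galois groups involved are topologically finitely generated. So invariants, cocycles, and cocycles with local trivializations are the solutions of finite linear systems over $\co_\kappa$ that do not depend on $m$.

Divide by $m$ and pass to the limit. We have $H^0(\Gamma_\cQ,V)=0$ because $\overline r$ is Schur. By local duality, each $v\in\cQ$ contributes at most $\dim(V^*)^{\phi_v}\le n$. This gives the inequality.

For $V=\ad r_\fp$ the right side is $t-d^-$. The left side is the dimension of the space of tuples $(x,(a_v)_{v\in S})$, where $x$ is a cocycle and $a_v$ trivializes it at $v$, modulo global coboundaries. Continuous $R^\loc$-derivations $R_\cQ^\square\to\kappa$ inject into this space. To see this, scale by a power of $u$ and apply the universal property over the ring $k+u\co_\kappa[\epsilon]/(\epsilon^2)$.
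\end{proof}

For any $\fq\in X_\cQ$, let $\cE(\fq)\subset M_n(\kappa(\fq))$ be the linear span of $\rho_\fq(\Gamma_\cQ^1)$. This is a subalgebra. It is stable under $\ad r_\fq$, as $\Gamma^1_\cQ$ is normal, and it does not change when $\cQ$ is enlarged.

Call $\fq$ \emph{toral} if $\rho_\fq(\tau_v)$ has distinct eigenvalues for some $v\in\cQ$. In that case choose a basis of the universal deformation in which $\phi_v$ is diagonal. Then $\tau_v$ is diagonal too, so $\cE(\fq)$ contains all diagonal matrices. Consequently $\cE(\fq)$ is spanned by the elementary matrices $E_{ij}$ with
\begin{equation}\label{pattern}
\rho(\gamma)_{ij}\notin\fq\quad\text{for some }\gamma\in\Gamma_\cQ^1.
\end{equation}

\begin{lemma}\label{kill}
If the one-dimensional prime $\fp$ is toral, there is a datum $\cQ'\supset\cQ$ with $\Sel^*_{\cQ'}(\cE(\fp))=0$.
\end{lemma}
\begin{proof}
Put $\cE=\cE(\fp)$, and let $v$ be as above. Let $x$ be a cocycle representing a non-zero class in $\Sel^*_\cQ(\cE)$. We claim that $x(\sigma)\notin(\sigma-1)\cE^*$ for some $\sigma\in\phi_v\Gamma_\cQ^1$.

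Suppose not. Each such $\rho_\fp(\sigma)$ lies in $\cE$ and is fixed by $\sigma$, so $\langle x(\sigma),\rho_\fp(\sigma)\rangle=0$. Let $\Gamma^2=\Gamma_\cQ^1\cap\ker\rho_\fp$. For $\gamma\in\Gamma^2$, comparing $\sigma$ with $\gamma\sigma$ gives $\langle x(\gamma),\rho_\fp(\sigma)\rangle=0$. The matrices $\rho_\fp(\sigma)$ span $\rho_\fp(\phi_v)\cE=\cE$. So $x$ vanishes on $\Gamma^2$.

By the hypothesis on $\zeta_p$, there is $z\in\Gamma'_\cQ$, of finite order prime to $p$, with $\br(z)$ scalar and $\varepsilon(z)\not\equiv1\pmod p$. Then $\rho_\fp(z)$ is scalar. So $z$ is central in $\Gamma'_\cQ/\Gamma^2$ and acts on $\cE^*(1)$ by a scalar different from $1$. Hence $H^1(\Gamma'_\cQ/\Gamma^2,\cE^*(1))=0$. As $p$ is odd, the class of $x$ is zero. This contradiction proves the claim.

Add a sequence with Frobenius $\sigma$, by Lemma \ref{cheb}. Classes in the new group $\Sel^*$ vanish on the new inertia element, so they form a subspace of the old group. This subspace does not contain $x$. We conclude by induction.
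\end{proof}

\begin{proposition}\label{enlarge}
Assume $d>2n^2|S|$, and fix $\theta$. Suppose given non-empty closed subsets $Y_\cQ\subset X_{\cQ,\theta}$, for all data $\cQ$ containing a fixed one, such that:
\begin{enumerate}
\item[(i)] $Y_\cQ\subset Y_{\cQ'}$ whenever $\cQ\subset\cQ'$;
\item[(ii)] each point of $Y_\cQ\cap X_\cQ^\Omega$ lies on an irreducible closed subset of $Y_\cQ$ of dimension at least $t(\cQ)+d^+$.
\end{enumerate}
Then some $Y_\cQ$ contains a good prime.
\end{proposition}
\begin{proof}
Put $W_\cQ=Y_\cQ\cap X_\cQ^\Omega$. It contains the closed point. By (ii), each of its components $W$ satisfies
\begin{equation}\label{lower}
\dim W\ge t(\cQ)+d^+-n^2|S|.
\end{equation}

Step (1): toral primes exist. Take $|\cQ|>\dim R/\varpi$, using Lemma \ref{cheb}. If the generic point of $W$ is not toral, then for each $v\in\cQ$ two of the $y_{v,i}$ agree on $W$. Then $W\cap\Spec R$ is cut out in $W$ by $(n-1)|\cQ|$ equations. So $\dim W\le(n-1)|\cQ|+\dim R/\varpi<t$, contradicting (\ref{lower}).

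Among all toral primes in all the $W_\cQ$, choose $\fp$ with $\dim\cE(\fp)$ maximal. Torality and the conditions (\ref{pattern}) are open, and the closed point is not toral. So after specializing we may assume that $\fp$ is one-dimensional. Put $\cE=\cE(\fp)$. By Lemma \ref{kill} and (i), we may enlarge $\cQ$ so that $\Sel^*_\cQ(\cE)=0$. If $\cE=M_n(\kappa)$, then $\fp$ is good by Lemma \ref{GW}. We assume that $\cE$ is proper and derive a contradiction.

\medskip
Step (2): tangent vectors take values in $\cE$. Let $W=\Spec B$ be a reduced component of $W_\cQ$ through $\fp$, with generic point $\fq$. Use the basis of (\ref{pattern}). The prime $\fq$ is toral, and each $E_{ij}$ in $\cE(\fp)$ lies in $\cE(\fq)$. By maximality, the two algebras are spanned by the same elementary matrices. So the $B$-span of these matrices is stable under $\Gamma_\cQ$.

A continuous derivation $B\to\kappa$ gives a first order deformation $(1+\epsilon x)r_\fp$ which preserves $\cE[\epsilon]$. Thus $[x(\gamma),\cE]\subset\cE$ for all $\gamma$. Since $\cE$ contains the diagonal matrices, this forces $x(\gamma)\in\cE$.

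As in Lemma \ref{GW}, the derivation is determined by the class of $x$ in $H^1(\Gamma_\cQ,\ad r_\fp)$. The finite $B$-module $\Omega_{B/k}$ has rank $\dim B$, because $k$ is perfect of characteristic $p$. So the derivations form a space of dimension at least $\dim B$. We conclude that
\[\dim W\le\dim H^1(\Gamma_\cQ,\cE).\]

Step (3): counting. The local Euler characteristic formula gives
\[\sum_{v\in S}\big(h^1_v(\cE)-h^0_v(\cE)\big)\le d\dim\cE+n^2|S|.\]
Together with Lemma \ref{GW}, this yields
\[\dim H^1(\Gamma_\cQ,\cE)\le t+n^2|S|+\sum_{v\mid\infty}\dim\cE^{c_v=-1}.\]
The $(-1)$-eigenspace of $c_v$ on $M_n$ consists of the self-adjoint matrices for a symmetric form. It has dimension $n(n+1)/2$ and generates $M_n$ as an algebra. So the proper subalgebra $\cE$ does not contain it, and the last sum is at most $d^+-d$. Thus $\dim W\le t+d^+-d+n^2|S|$. This contradicts (\ref{lower}), since $d>2n^2|S|$.
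\end{proof}

\subsection{Automorphy lifting}\label{sec:lift}

\begin{theorem}\label{RT}
Assume Hypothesis \ref{hyp} and one of the following:
\begin{enumerate}
\item[(a)] $\br$ is irreducible and $\br(\Gal_{F(\zeta_p)})$ is adequate;
\item[(b)] $\br(\Gal_{F(\zeta_p)})$ contains an element with $n$ distinct eigenvalues, and $d>2n^2|S|$.
\end{enumerate}
Then $R_{\theta_0}^Z\to\bT_{\theta_0}$ is surjective with nilpotent kernel, and $R_{\theta_0}$ is equidimensional of dimension $1+d^+$. Every $\overline\Q_p$-point of $R_{\theta_0}$ has a non-zero Hecke eigenspace in $\widehat S(U^p,E)\otimes_E\overline\Q_p$.
\end{theorem}
\begin{proof}
It suffices to prove (\ref{dimT}) and $\cA_{\cQ,\theta_0}=X_{\cQ,\theta_0}$ for one datum $\cQ$. Indeed, (A3) then gives the equality for the empty datum. Proposition \ref{fibres} for $M_{\cQ,\theta_0}$ gives the eigenvectors, which factor through $M_{\theta_0}$. Step (1) below, whose height argument applies in both cases, shows that $\dim\bT_{\theta_0}\le1+d^+$. So Proposition \ref{fibres} also applies to $M_{\theta_0}$ and gives equidimensionality.

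In case (a), replace the places of \S\ref{sec:aux} by those of \cite[Prop.~4.4, Prop.~5.9]{Th12}, as in \cite[\S5.2]{Ding}. Each contributes one variable $y$, and $Z$ acts trivially. The same limits give rings and modules with the properties listed before Lemma \ref{pres}. By the choice of these places, $R_\cQ^\square$ is generated over $R^\loc$ by $t-d^-$ elements. So the closed point is good, and the two parts of Lemma \ref{good} give what we need. Now assume (b).

\medskip
Step (1): (\ref{dimT}) holds for every datum. Let $\eta$ be a minimal prime of $\bT_{\cQ,\theta}$, and let $\cQ'\supset\cQ$. Put $l=t(\cQ')-t(\cQ)$. The $l$ new variables form a regular sequence on $(M_{\cQ',\theta})_\eta$, with quotient $(M_{\cQ,\theta})_\eta$. This quotient is killed by a power of $\eta$. It is non-zero, because $\bT_{\cQ,\theta}$ embeds in a finite power of $M_{\cQ,\theta}$. Hence $H^l_\eta((M_{\cQ',\theta})_\eta)\ne0$, and $\eta$ has height at least $l$ in $\bT_{\cQ',\theta}$.

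So a component of $\cA_{\cQ,\theta}$ of dimension greater than $1+t(\cQ)+d^+$ lies in a component of $\cA_{\cQ',\theta}$ of dimension greater than $1+t(\cQ')+d^+$. If such components exist, their unions $Y_\cQ$ satisfy the conditions of Proposition \ref{enlarge}. Then one of them contains a good prime, contradicting Lemma \ref{good}(1).

\medskip
Let $\cB_{\cQ,\theta}$ be the union of the components of $X_{\cQ,\theta}$ not contained in $\cA_{\cQ,\theta}$, and put $Y_\cQ=\cA_{\cQ,\theta}\cap\cB_{\cQ,\theta}$. By (A3), both $\cB_{\cQ,\theta}$ and $Y_\cQ$ increase with $\cQ$. If $\cB_{\cQ,\theta}$ is non-empty, then $Y_\cQ$ contains the closed point. By Lemma \ref{good}(2), no $Y_\cQ$ contains a good prime. So, by Proposition \ref{enlarge}, all the $\cB_{\cQ,\theta}$ are empty once we verify its condition (ii).

\medskip
Step (2): $\theta=\theta_1$. Let $\fp\in Y_\cQ\cap X_\cQ^\Omega$. Take the presentation of Lemma \ref{pres}, and let $B$ be the completion of $R^\loc_\theta[[x]]$ at $\fp$. By (L1) and excellence, Lemma \ref{comp} applies to $B$. So $\Spec B$ is irreducible.

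Grothendieck's connectedness theorem \cite[\S19.2]{BS} now says the following. If $V(f_1,\dots,f_l)\subset\Spec B$ is a union of two closed subsets, neither containing the other, then their intersection has dimension at least $\dim B-l-1$. Apply this to the preimages of $\cA_{\cQ,\theta}$ and $\cB_{\cQ,\theta}$. Each has dimension at least $\dim B-l$, by (A1) and Lemma \ref{pres}. So the bound also holds if one contains the other.

Thus $Y_\cQ$ has an irreducible closed subset through $\fp$ of dimension at least
\[\dim R_\theta^\loc+m-l-1-n^2|S|=t+d^+.\]
This is (ii). Hence $\cA_{\cQ,\theta_1}=X_{\cQ,\theta_1}$ for every $\cQ$.

\medskip
Step (3): $\theta=\theta_0$. By Step (2) and (A2), $\cA_{\cQ,\theta_0}$ contains the whole special fibre of $X_{\cQ,\theta_0}$. So $Y_\cQ$ contains the special fibre of $\cB_{\cQ,\theta_0}$. By Lemma \ref{pres}, all components of the latter special fibre have dimension at least $t+d^+$. This is (ii) again, and $\cA_{\cQ,\theta_0}=X_{\cQ,\theta_0}$.
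\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $\rho$ is semisimple. In both cases of condition 3, $\br$ is multiplicity free with conjugate self-dual constituents. By \cite{BeCh} and \cite[Lem.~2.1.5]{CHT}, $\rho_\Pi$ extends to an integral $\cG_n$-valued homomorphism with our multiplier. Let $\overline r$ be its reduction. As in the proof of Lemma \ref{points}, its restriction to $\Gal_F$ is $\br$.

By \cite[Lem.~4.1.2]{CHT}, choose a solvable totally real Galois extension $L^+/F^+$ such that, with $L=L^+F$:
\begin{itemize}
\item $L^+$ is linearly disjoint over $F^+$ from a finite Galois extension containing $\overline F^{\ker\overline r}(\zeta_p)$ and the field cut out by the component group of the Zariski closure of $\rho_\Pi(\Gal_F)$;
\item $L/L^+$ is unramified at all finite places, and $4\mid[L^+:\Q]$;
\item the set $S$ of places of $L^+$ lying above $p$, or above a place where $\rho$ or $\Pi$ ramifies, consists of places split in $L$;
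\item at each $v\in S$ prime to $p$, $\br$ is trivial, $\mathbf Nv\equiv1\pmod{p^n}$, and $\rho$ and $\rho_\Pi$ are unipotently ramified.
\end{itemize}
Next take the compositum with a totally real cyclic extension of $F^+$ of large prime degree, in which the places below $S$ are inert. This preserves the conditions above and the number $|S|$, and achieves $[L^+:\Q]>2n^2|S|$.

Linear disjointness preserves condition 3. It also keeps the base change of $\Pi$ cuspidal, since it rules out a self-twist at each cyclic step. There is a definite unitary group over $L^+$, attached to $L$ and quasi-split at all finite places. By \cite[Thm.~5.4]{Lab}, the base change of $\Pi$ descends to it. The descent is unramified outside $S$ and has Iwahori-fixed vectors at the places of $S$ prime to $p$. So Hypothesis \ref{hyp} holds over $L$.

Choose $\theta_0|_\mu$ to match $\det\rho$. By Lemma \ref{points}, $\rho|_{\Gal_L}$ is a point of $R_{\theta_0}$, and Theorem \ref{RT} applies.
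\end{proof}

\end{document}
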